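\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newtheorem{corollary}{Corollary}
\newtheorem{assumption}{Assumption}
\newtheorem{proposition}{Proposition}

\newenvironment{proof}{\noindent {\it Proof.}}{\hfill$\Box$\medskip}
\newenvironment{proofof}[1]{\noindent {\it Proof of #1.}}{\hfill$\Box$\medskip}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cC}{\mathcal{C}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{\bf Failure of the Bethe--Sommerfeld conjecture \\ for the Maxwell operator \\ with a continuous periodic permittivity}
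\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Bethe--Sommerfeld conjecture for photonic crystals asserts that a periodic
Maxwell operator has only finitely many spectral gaps. We disprove it for
three-dimensional, isotropic, non-magnetic media with a continuous permittivity.
In fact, a generic continuous permittivity with a given cubic lattice of periods
produces infinitely many complete gaps, and the same is true in H\"older classes
with a small exponent. The gaps are opened by three orthogonal mirrors made of weak
Bragg gratings, each of which is described by a coupled-mode system. The mirrors
are first constructed for an auxiliary operator, which is then realized by a
dielectric medium through Lyapunov--Schmidt reductions in Fourier space.
\end{abstract}

\section{Introduction}

Complete band gaps are intervals of frequencies at which a periodic medium carries
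no waves of any direction or polarization. In an isotropic non-magnetic
dielectric, an electric field of frequency $\omega$ satisfies the Maxwell system
\begin{equation}
\label{Maxwell} \curl \curl E = \omega^2 \varepsilon(x) E,
\end{equation}
where $E : \R^3 \to \C^3$ and the permittivity $\varepsilon(x)$ is a positive
scalar function, $2\pi$-periodic in each variable. The operator
$M_\varepsilon = \varepsilon^{-1} \curl \curl$ is self-adjoint, non-negative and
unbounded in $L^2(\R^3;\C^3)$ with the weight $\varepsilon$. By the Floquet--Bloch
theory, $\omega^2 > 0$ belongs to the spectrum $\sigma(M_\varepsilon)$ if and only
if (\ref{Maxwell}) has a non-zero solution $E$ such that $e^{-i\theta\cdot x}E(x)$
is periodic for some $\theta \in \R^3$ \cite{Kuchment}. A gap is a bounded
component of $\R \setminus \sigma(M_\varepsilon)$.

A Schr\"odinger operator with a smooth periodic potential has finitely many gaps in
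every dimension higher than one. This is the classical Bethe--Sommerfeld
conjecture, whose proof was completed by Parnovski \cite{Parnovski}. Its analogue
for the Maxwell operator is a long-standing problem in the theory of photonic
crystals (see \cite{Kuchment,Vorobets}). Vorobets \cite{Vorobets} confirmed it for
two-dimensional crystals with a sufficiently smooth separable permittivity.
Recently Ammari, Gao and Qiu \cite{AGQ} found rough matrix coefficients for which a
scalar divergence-form operator in the plane has infinitely many gaps. They
deferred the three-dimensional system to later work and left the finiteness of the
number of gaps for {\em continuous} coefficients as a conjecture.

We show that the conjecture is false for continuous coefficients, already for the
system (\ref{Maxwell}). For $0 \leq \alpha < 1$, let $X^\alpha$ be the closure of
the smooth real $2\pi\Z^3$-periodic functions in the H\"older norm $C^{0,\alpha}$.
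In particular, $X^0$ consists of all continuous periodic functions with the
supremum norm. Let $X^\alpha_+$ be the open subset of strictly positive functions.
Our main result is the following.

\begin{theorem}
\label{theorem-main} Let $0 \leq \alpha < \frac{1}{100}$. There is a dense
$G_\delta$ subset of $X^\alpha_+$ such that, for every $\varepsilon$ in this
subset, the spectrum $\sigma(M_\varepsilon)$ has infinitely many gaps.
\end{theorem}

\begin{corollary}
\label{corollary-main} For every $\delta > 0$, there is a H\"older continuous
periodic permittivity with $1 \leq \varepsilon(x) \leq 1 + \delta$ such that the
Maxwell system (\ref{Maxwell}) has complete band gaps at arbitrarily high
frequencies.
\end{corollary}

To prove Theorem \ref{theorem-main}, we must open a gap at a high frequency by a
small perturbation of a given inhomogeneous medium, without enlarging the period
cell. It suffices to do this for the following dense class of media.

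\begin{assumption}
\label{assumption} The function $\varepsilon_0$ is smooth, positive and
$2\pi\Z^3$-periodic. There is $r \in (0,1)$ such that
$\partial_j \varepsilon_0(x) = 0$ whenever $|x_j| \leq 3r$, for $j = 1,2,3$.
\end{assumption}

\begin{theorem}
\label{theorem-gap} Let Assumption \ref{assumption} hold. For all sufficiently
small $h$ with $h^{-1} \in \mathbb{N}$, there exist a smooth positive
$2\pi\Z^3$-periodic function $\varepsilon_h$ and a frequency
$\omega_h \in [h^{-12}, 2h^{-12}]$ such that
\begin{equation}
\label{bound-epsilon} \| \varepsilon_h - \varepsilon_0 \|_{L^\infty} \leq C h^{1/2},
\qquad \| \nabla(\varepsilon_h - \varepsilon_0) \|_{L^\infty} \leq C h^{1/2 - 50},
\end{equation}
with $C$ independent of $h$, and
$\lambda \omega_h^2 \notin \sigma(M_{\varepsilon_h})$ whenever
$|\lambda - 1| \leq h^{37}$.
\end{theorem}

The closest earlier result is that of \cite{AGQ}. It concerns planar TE modes in
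anisotropic media, and genericity is understood there in the $L^1$ metric, for
which a thin layer of large contrast is a small perturbation. Theorem
\ref{theorem-main} treats the full vector system with a scalar coefficient, and its
perturbations have to be uniformly small. Such perturbations are weak scatterers.
Complete gaps in three dimensions have been computed for refractive index contrasts
down to $1.9$ in \cite{Men} and $1.55$ in \cite{Itin}, and they were predicted for
all contrasts on heuristic grounds in \cite{Maiwald}.

Our starting point is the work of Pelinovsky and Schneider \cite{PS}. They
separate the resonant Fourier modes of a weakly periodic problem from the remaining
ones, eliminate the latter by a Lyapunov--Schmidt reduction, and obtain a
coupled-mode system with a narrow gap. They also point out an obstacle in higher
dimensions: the resonant wave vectors fill a circle or a sphere, which a fixed
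number of small windows cannot cover. We use a growing number of gratings, placed
one after another in three slabs around the coordinate planes. Each grating stops
the waves in one window of the normal wave number. We then apply the
Lyapunov--Schmidt reduction in the inverse direction. The reduced operator is
prescribed, and a non-resonant modulation of the permittivity is chosen to produce
it with a high order of accuracy.

Several ingredients come from other works. Concatenation of periodic pieces with
different gaps is Avila's device for producing thin spectra in one dimension
\cite{Avila} (see \cite{DFL} for the continuum). It was extended to separable
multi-dimensional Schr\"odinger operators in \cite{DFG}, where the periods tend to
infinity. Our auxiliary operator combines Witten's deformation of the exterior
derivative \cite{Witten} with an elliptic extension of the Maxwell system as in
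\cite{Picard}. Separable models of photonic crystals were studied in
\cite{Kawakami}. Two-scale expansions, oscillating test functions and
small-amplitude homogenization are classical \cite{BLP,Tartar}. The new points are
that the three mirrors remain opaque on an inhomogeneous background and at their
intersections, and that a scalar permittivity can reproduce them with an error
smaller than the distance between neighboring bands.

The paper has three further sections. Section 2 constructs the mirrors and opens a
gap for the auxiliary operator. Section 3 obtains this operator as the reduction of
an anisotropic non-magnetic medium. Section 4 passes to isotropic media and proves
Theorems \ref{theorem-main} and \ref{theorem-gap}.

\section{Coupled-mode reductions for Bragg mirrors}

Let Assumption \ref{assumption} hold. We measure lengths in units comparable to the
wavelength and set
\begin{equation}
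\label{scales} L = h^{-12}, \qquad \eta = h^4, \qquad c(x) = \varepsilon_0(x/L).
\end{equation}
Until the proof of Theorem \ref{theorem-main}, a periodic function of $x$ has the
period $2\pi L$ in each variable. A periodic function that depends on $h$ is called
{\em regular} if it is bounded uniformly in $h$ together with each of its
derivatives. A {\em Bloch field} is a function $U$ such that
$e^{-i\theta\cdot x}U$ is periodic, where $\theta \in [0,L^{-1}]^3$. All fields in
one statement have the same $\theta$. We write
$$
\| U \|_n^2 = \sum_{|\beta| \leq n} \int_{[-\pi L,\pi L]^3} |\partial^\beta U|^2 dx .
$$
Constants $C$ and the constants implied by $O(\cdot)$ do not depend on $h$ or
$\theta$. The symbol $O(h^\infty)$ stands for a quantity which is $O(h^n)$ for
every $n$.

We first show that a single weak grating has a gap of width comparable to $\eta$
(Lemma \ref{lemma-grating}). A row of such gratings makes the flux of every Bloch
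wave of bounded frequency negligible (Lemma \ref{lemma-flux}). The bands are then
too short to cover an interval, which yields a gap (Proposition
\ref{proposition-model}).

The gratings and their spectral windows are
$$
m_0(t) = 5\eta, \quad I_0 = (-5\eta,5\eta), \qquad
m_j(t) = 4\eta \cos(2k_j t), \quad
I_j = \{ \lambda \in \R : \; | |\lambda| - k_j | < \eta \},
$$
where $k_j = (j+4)\eta$ and $j \geq 1$.

\begin{lemma}
\label{lemma-grating} If $j \geq 0$ and $\lambda \in I_j$, then $\lambda^2$ is in
the resolvent set of both operators $-\partial_t^2 + m_j^2 \pm m_j'$ in $L^2(\R)$.
\end{lemma}

\begin{proof}
The case $j = 0$ is clear. For $j \geq 1$, consider
$$
{\cal D} = \begin{pmatrix} -i\partial_t & m_j \\ m_j & i\partial_t \end{pmatrix},
\qquad
{\cal D}^2 = -\partial_t^2 + m_j^2 + m_j' \begin{pmatrix} 0 & -i \\ i & 0 \end{pmatrix}.
$$
Thus ${\cal D}^2$ is unitarily equivalent to the direct sum of the two operators.
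The last matrix anticommutes with ${\cal D}$, so $\sigma({\cal D})$ is symmetric
about zero. It is therefore enough to invert ${\cal D} - \lambda$ for
$|\lambda - k_j| < \eta$. The substitution $(u e^{ik_jt}, v e^{-ik_jt})$ turns
${\cal D} - \lambda$ into ${\cal D}_0 + {\cal D}_1 + k_j - \lambda$, where
$$
{\cal D}_0 = \begin{pmatrix} -i\partial_t & 2\eta \\ 2\eta & i\partial_t \end{pmatrix},
\qquad
{\cal D}_1 = 2\eta \begin{pmatrix} 0 & e^{-4ik_jt} \\ e^{4ik_jt} & 0 \end{pmatrix}.
$$
Here ${\cal D}_0$ is the linear coupled-mode operator, and $|{\cal D}_0|$ is the
Fourier multiplier $(p^2 + 4\eta^2)^{1/2}$. The operator ${\cal D}_1$ shifts $p$ by
$\pm 4k_j$, and $\max(|p|,|p \pm 4k_j|) \geq 2k_j$. Hence
$$
\left\| |{\cal D}_0|^{-1/2} ({\cal D}_1 + k_j - \lambda) |{\cal D}_0|^{-1/2} \right\|
\leq \frac{2\eta}{\sqrt{4\eta k_j}} + \frac12 \leq \frac{1}{\sqrt5} + \frac12 < 1 .
$$
Since $|{\cal D}_0|^{-1/2}{\cal D}_0|{\cal D}_0|^{-1/2}$ is unitary, the inverse is
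given by a Neumann series.
\end{proof}

We now define the auxiliary operator. Let $m(t)$ be a smooth real periodic function
with $|m| \leq 1$. On differential forms of all degrees in $\R^3$, let $w$ be the
multiplication by $c$ in degree one and by $1$ in the other degrees. Set
\begin{equation}
\label{operator-M} d_m = \sum_{j=1}^3 dx_j \wedge (\partial_j + m(x_j)), \qquad
{\bf d} = w^{1/2} d_m w^{-1/2}, \qquad \cM = {\bf d} + {\bf d}^* .
\end{equation}
The operators $\partial_j + m(x_j)$ commute, so ${\bf d}^2 = 0$. The operator $\cM$
is a symmetric system $-i\sum_j A_j \partial_j + A_0$ with bounded coefficients and
Hermitian matrices $A_1,A_2,A_3$. In each degree, ${\bf d}$ is the exterior
derivative $d$ times one of the factors $1$, $c^{1/2}$, $c^{-1/2}$, plus a bounded
term of order zero. The identities
$\|\cM U\|_0^2 = \|{\bf d}U\|_0^2 + \|{\bf d}^*U\|_0^2$ and
$\|dU\|_0^2 + \|d^*U\|_0^2 = \|\nabla U\|_0^2$ therefore give
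\begin{equation}
\label{elliptic} \|U\|_1 \leq C_0 \left( \|\cM U\|_0 + \|U\|_0 \right),
\end{equation}
where $C_0$ depends only on $\varepsilon_0$.

Put $\Lambda = 6C_0$ and $J = \lceil \Lambda/\eta \rceil$. Divide $[-rL,rL]$ into
$J+1$ intervals of equal length $5\ell$ with centers $t_0,\dots,t_J$. By
(\ref{scales}), we have $\eta\ell \geq C^{-1}h^{-4}$. Fix
$\zeta \in C_0^\infty(-\frac52,\frac52)$ with $0 \leq \zeta \leq 1$ and $\zeta = 1$
on $[-2,2]$. From now on, $m$ is the periodic function given by
\begin{equation}
\label{mirror} m(t) = \sum_{j=0}^J \zeta\left( \frac{t - t_j}{\ell} \right) m_j(t),
\qquad |t| \leq \pi L .
\end{equation}
The wave numbers $k_1,\dots,k_J$ are uniformly bounded, so $h^{-4}m$ is regular.

\begin{lemma}
\label{lemma-flux} Let $U$ be a Bloch field with $\cM U = \omega U$,
$|\omega| \leq \frac52$ and $\|U\|_0 = 1$. Then
$\langle A_j U, U \rangle = O(h^\infty)$ for $j = 1,2,3$, where the inner product
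is taken over the period cell.
\end{lemma}

\begin{proof}
The three directions are alike, and we treat $A_1$. We work on the cylinder
$\R \times [-\pi L,\pi L]^2$ with the Bloch conditions in $x_2$ and $x_3$. Define
$\cM^\flat$ by (\ref{operator-M}), with $c$ replaced by $c(0,x_2,x_3)$ and with
$m(x_1)$ replaced by zero for $|x_1| > rL$. This operator is self-adjoint on the
domain $H^1$ and satisfies (\ref{elliptic}) on the cylinder. By Assumption
\ref{assumption}, it coincides with $\cM$ for $|x_1| \leq 3rL$.

{\em Step 1: a commuting operator.} Let $Q = \partial_1 + m(x_1)$, with the
truncated function $m$. Let $K$ act as $Q^*Q = -\partial_1^2 + m^2 - m'$ on the
components of a form without $dx_1$, and as $QQ^* = -\partial_1^2 + m^2 + m'$ on
the components with $dx_1$. For a bounded Borel function $\varphi$, the operator
$\varphi(K)$ preserves $H^1$. It commutes with $dx_1 \wedge Q$ and its adjoint,
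because $\varphi(QQ^*)Q = Q\varphi(Q^*Q)$. It also commutes with $w$ and with the
other terms of $d_m$ and $d_m^*$, which involve neither $x_1$ nor $dx_1$. Thus
$\varphi(K)$ commutes with $\cM^\flat$. In particular, the spectral subspace of
$\cM^\flat$ for $[-3,3]$ reduces $K$. For $V$ in this subspace, (\ref{elliptic})
gives
\begin{equation}
\label{joint} \| K^{1/2} V \|_0^2 \leq 2\|V\|_1^2 \leq 32 C_0^2 \|V\|_0^2
\leq \Lambda^2 \|V\|_0^2 .
\end{equation}

{\em Step 2: transfer to the cylinder.} Fix $f \in C_0^\infty(-3,3)$ with $f = 1$
on $[-\frac52,\frac52]$. Let $U^\flat$ be equal to $U$ for $|x_1| \leq 3rL$ and to
zero elsewhere, and set
$$
\tilde U = f(\cM^\flat) U^\flat, \qquad W = (\cM^\flat - \omega)\tilde U .
$$
Both fields are $O(1)$ in $L^2$. A symmetric hyperbolic system has a finite speed
of propagation, so $e^{it\cM^\flat}U^\flat = e^{it\omega}U$ for $|x_1| \leq 2rL$
and $|t| \leq L/C$. Writing $f(\lambda)$ and $(\lambda - \omega)f(\lambda)$ as
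Fourier integrals, we obtain
\begin{equation}
\label{transfer} \tilde U = U + O(h^\infty), \qquad W = O(h^\infty)
\qquad \mbox{in } L^2(|x_1| \leq 2rL).
\end{equation}

{\em Step 3: decomposition into windows.} Choose even functions
$\varphi_j \in C_0^\infty(I_j)$, $0 \leq j \leq J$, with
$|\varphi_j^{(n)}| \leq C_n\eta^{-n}$ and $\sum_j \varphi_j = 1$ on
$[-\Lambda,\Lambda]$. Set $U_j = \varphi_j(\sqrt K)\tilde U$. By Step 1,
$$
\tilde U = \sum_{j=0}^J U_j, \qquad (\cM^\flat - \omega)U_j = \varphi_j(\sqrt K) W .
$$
In the representation
$$
\varphi_j(\sqrt K) = \frac{1}{2\pi}\int_\R \hat\varphi_j(t)\cos(t\sqrt K)\,dt,
$$
the part $|t| > \ell$ has the norm $O(h^\infty)$ uniformly in $j$, since
$|\hat\varphi_j(t)| \leq C_n \eta (\eta|t|)^{-n}$ and $\eta\ell \geq C^{-1}h^{-4}$.
The operator $\cos(t\sqrt K)$ propagates along $x_1$ with unit speed, and
$\ell \leq rL$. Therefore (\ref{transfer}) implies
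\begin{equation}
\label{window-equation} (\cM - \omega)U_j = O(h^\infty) \qquad
\mbox{in } L^2(|x_1| \leq rL).
\end{equation}
Next, $m = m_j$ for $|x_1 - t_j| \leq 2\ell$. Hence, for $|t| \leq \ell$, the
values of $\cos(t\sqrt K)\tilde U$ in $|x_1 - t_j| \leq \ell$ do not change when
$K$ is replaced by the operator $K_j$ built from $m_j$ on the whole line. Lemma
\ref{lemma-grating} says that $\varphi_j(\sqrt{K_j}) = 0$. Consequently,
\begin{equation}
\label{window-small} U_j = O(h^\infty) \qquad \mbox{in } L^2(|x_1 - t_j| \leq \ell).
\end{equation}

{\em Step 4: conservation of the flux.} For a non-negative $g \in C_0^\infty(\R)$
with unit integral, put ${\cal F}_g(V) = \langle g(x_1)A_1V,U\rangle$, with
integration over the cylinder. If $\tilde g$ is another such function, then
$g - \tilde g = \chi'$, where $\chi$ has compact support and $|\chi| \leq 1$. Since
$[\cM,\chi] = -i\chi'A_1$ and $\cM U = \omega U$, we have
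\begin{equation}
\label{conservation} {\cal F}_g(V) - {\cal F}_{\tilde g}(V)
= -i\langle \chi(\cM - \omega)V,U\rangle .
\end{equation}
Thus ${\cal F}_g(U)$ does not depend on $g$, and the quantity to be estimated is
$2\pi L\,{\cal F}_g(U)$. Let $g_j$ be translates of one such function, supported in
$|x_1 - t_j| \leq 1$. We use (\ref{transfer}), then (\ref{window-equation}) and
(\ref{conservation}), and finally (\ref{window-small}):
$$
{\cal F}_{g_0}(U) = \sum_{j=0}^J {\cal F}_{g_0}(U_j) + O(h^\infty)
= \sum_{j=0}^J {\cal F}_{g_j}(U_j) + O(h^\infty) = O(h^\infty).
$$
Here $J = O(h^{-4})$, and the factor $2\pi L$ does not affect the estimate.
\end{proof}

Let us identify forms of degrees one and two with vector fields. Then $d_m$ acts on
one-forms as
$$
\cC u = \curl u + {\bf m}\times u, \qquad {\bf m}(x) = (m(x_1),m(x_2),m(x_3)).
$$

\begin{proposition}
\label{proposition-model} For all small $h$, there is $\omega \in [1,2]$ with the
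following property. For every $\theta$ and every smooth Bloch vector field $F$,
there is a smooth Bloch vector field $u$ such that
\begin{equation}
\label{model} (\cC^*\cC - \omega^2c)u = F, \qquad
\|u\|_n \leq C_n h^{-36}\|F\|_n \quad \mbox{for all } n \geq 0 .
\end{equation}
\end{proposition}

\begin{proof}
The operator $\cM$ on Bloch fields is unitarily equivalent to
$\cM + \sum_j\theta_jA_j$ on periodic fields, which has a compact resolvent. As
functions of one variable $\theta_j$, its eigenvalues form analytic branches with
derivatives $\langle A_jU,U\rangle$, where $U$ is a normalized eigenfunction
\cite[Chapter VII]{Kato}. We join $\theta$ to $0$ by three segments parallel to the
axes and apply Lemma \ref{lemma-flux}. It follows that every eigenvalue in
$[-\frac94,\frac94]$ lies within $O(h^\infty)$ of an eigenvalue for $\theta = 0$.

By (\ref{elliptic}) and the min--max principle for the periodic Laplacian, there
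are at most $CL^3 = Ch^{-36}$ eigenvalues in $[-3,3]$ for $\theta = 0$. Hence there
is $\omega \in [1,2]$ such that $\pm\omega$ are at a distance at least $h^{36}/C$
from all eigenvalues for all $\theta$. The coefficients of $\cM$ are regular, so we
can apply (\ref{elliptic}) to derivatives and obtain
$$
\|(\cM^2 - \omega^2)^{-1}V\|_{n+2} \leq C_nh^{-36}\|V\|_n .
$$
The operator $\cM^2 = {\bf d}^*{\bf d} + {\bf d}{\bf d}^*$ preserves the degree,
and ${\bf d}^2 = 0$ gives
$$
({\bf d}^*{\bf d} - \omega^2)(1 - \omega^{-2}{\bf d}{\bf d}^*) = \cM^2 - \omega^2 .
$$
On one-forms, ${\bf d}^*{\bf d} = c^{-1/2}\cC^*\cC c^{-1/2}$. Therefore
$u = c^{-1/2}(1 - \omega^{-2}{\bf d}{\bf d}^*)(\cM^2 - \omega^2)^{-1}c^{-1/2}F$
satisfies (\ref{model}).
\end{proof}

\section{Lyapunov--Schmidt reductions for anisotropic media}

Fix $\omega$ as in Proposition \ref{proposition-model} and put $b = \omega^2c$. The
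functions $b$ and $b^{-1}$ are regular, and
\begin{equation}
\label{target} \cC^*\cC - b = \cL + h^4{\cal B}, \qquad \cL = \curl\curl - b,
\end{equation}
where ${\cal B}$ is a real symmetric first-order differential operator with regular
coefficients. This is not a Maxwell operator of the form (\ref{Maxwell}). We shall
replace $h^4{\cal B}$ by a rapidly oscillating symmetric matrix. The harmonics
generated by this matrix are non-resonant and can be eliminated to every order
(Lemma \ref{lemma-inverse}). The elimination produces differential operators which
are sufficiently varied (Lemma \ref{lemma-span}) to match (\ref{target}) with any
prescribed accuracy (Proposition \ref{proposition-tensor}).

The computation is algebraic. We use an indeterminate $z$, which will be set equal
to $h$ after truncation. Let ${\cal R}$ be the algebra of formal series
$\sum_{n\geq0}z^nT_n$, where $T_n$ is a $3\times3$ matrix differential operator of
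order at most $n$ with regular coefficients. Let $D = -i\nabla$. Under the Weyl
quantization $\xi \mapsto zD$, the elements of ${\cal R}$ correspond bijectively to
symbols $s(x,\xi,z)$, which are formal power series in $(\xi,z)$ with regular
matrix coefficients. We need the following elementary properties.
\begin{itemize}
\item[(i)] A monomial $z^n\xi^\beta s(x)$ corresponds to $z^{n+|\beta|}$ times a
differential operator.
\item[(ii)] The symbol of a product equals the product of the symbols modulo $z$.
\item[(iii)] An operator is symmetric and real if and only if its symbol satisfies
\begin{equation}
\label{symmetry} s(\xi)^* = s(\xi), \qquad \overline{s(\xi)} = s(-\xi),
\end{equation}
where $\xi$ and $z$ are treated as real variables.
\end{itemize}
For a differential operator $T$ and $p \in \Z^3$, let $T_p$ be obtained from $T$ by
replacing $D$ with $D + p/z$. It describes the action of $T$ on the amplitude of
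the harmonic $e^{ip\cdot x/z}$.

\begin{lemma}
\label{lemma-inverse} For $p \neq 0$, there is $G_p \in {\cal R}$ with
$\cL_pG_p = I$, $G_p^* = G_p$ and $\overline{G_p} = G_{-p}$. Its symbol is equal
modulo $z$ to the Taylor series in $\xi$ of
\begin{equation}
\label{symbol-G} -\frac{1}{b(x)}\,\frac{(p+\xi)(p+\xi)^T}{|p+\xi|^2} .
\end{equation}
\end{lemma}

\begin{proof}
A direct computation gives
$$
\cL\,(I + \nabla b^{-1}\dv) = -\Delta - b + (\nabla\log b)\dv =: {\cal N}.
$$
The operator $z^2{\cal N}_p$ belongs to ${\cal R}$ and has the symbol $|p+\xi|^2$
modulo $z$. Its constant term $|p|^2$ is non-zero, so it is invertible in
${\cal R}$. The element
$$
G_p = \left( z^2 - (p+zD)\,b^{-1}(p+zD)^T \right)(z^2{\cal N}_p)^{-1}
$$
is a right inverse of $\cL_p$ with the leading symbol (\ref{symbol-G}). Since
$\cL_p$ is symmetric, $G_p^*$ is a left inverse in the algebra of formal Laurent
series. Hence $G_p^* = G_p$ and the inverse is unique. The identity
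$\overline{\cL_p} = \cL_{-p}$ now gives $\overline{G_p} = G_{-p}$.
\end{proof}

Fix $N = 37$. Let ${\cal P}$ be the finite-dimensional real space of $3\times3$
matrix polynomials $s(\xi)$ of degree less than $N$ which satisfy (\ref{symmetry}).
Its subspace ${\cal P}_0$ of constants consists of the real symmetric matrices. For
$p \in \R^3\setminus\{0\}$ and $v \in \C^3$, define
\begin{equation}
\label{jets} \gamma_v(p) = \frac{|v^Tp|^2}{|p|^2}, \qquad
q_{p,v}(\xi) = \gamma_v(p+\xi)\,\bar vv^T + \gamma_v(p-\xi)\,v\bar v^T .
\end{equation}
We identify $q_{p,v}$ with its Taylor polynomial in ${\cal P}$.

\begin{lemma}
\label{lemma-span} There are finitely many $p_i \in \Z^3\setminus\{0\}$,
$v_i \in \C^3$ and $a_i^0 > 0$, with all vectors $\pm p_i$ distinct, such that the
polynomials $q_i = q_{p_i,v_i}$ span ${\cal P}$ modulo ${\cal P}_0$ and
$\sum_i(a_i^0)^2q_i \in {\cal P}_0$.
\end{lemma}

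\begin{proof}
We claim that the convex cone generated by all $q_{p,v}$ in
${\cal P}/{\cal P}_0$ is the whole space. Otherwise, there is a non-zero linear
functional
$$
\Phi(s) = \sum_{1\leq|\beta|<N}\tr\left( X_\beta\,\partial^\beta s(0) \right),
\qquad X_\beta^* = X_\beta, \quad \overline{X_\beta} = (-1)^{|\beta|}X_\beta,
$$
which is non-negative on every $q_{p,v}$. We have
$\Phi(q_{p,v}) = 2\sum_\beta(v^TX_\beta\bar v)\,\partial^\beta\gamma_v(p)$. Let
$n \geq 1$ be the largest value of $|\beta|$ with $X_\beta \neq 0$. The function
$\partial^\beta\gamma_v$ is homogeneous of degree $-|\beta|$. Letting $p \to 0$
along rays, we find that
$$
f_v(p) := P_v(\partial)\gamma_v(p) \geq 0 \quad \mbox{for } p \neq 0, \qquad
\mbox{where} \quad P_v(y) = \sum_{|\beta|=n}(v^TX_\beta\bar v)\,y^\beta .
$$

If $n$ is odd, then $f_v$ is odd, and so $f_v = 0$ for all $v \in \C^3$. Let $n$ be
even and let $v$ be a real unit vector. Choose a unit vector $\nu$ with
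$(v\cdot\nu)^2 = \frac13$ and write $p = p' + t\nu$ with $p' \perp \nu$. The mean
of $(v\cdot p)^2$ over rotations about $\nu$ is $\frac13t^2 + \frac13|p'|^2$, so the
mean of $\gamma_v$ is the constant $\frac13$. Hence $\partial_t^n\gamma_v$ has zero
integral over the disk $\{t = 1,\ |p'| \leq R\}$. All other terms of $f_v$ in these
coordinates are derivatives in $p'$ of functions homogeneous of degree $1-n$. By
the divergence theorem,
$$
0 \leq \int_{|p'|\leq R}f_v(p'+\nu)\,dp' \leq CR^{2-n}, \qquad R \geq 1 .
$$
If $n \geq 4$, then $f_v$ vanishes on the plane $t = 1$, and by homogeneity on a
half-space. If $n = 2$, we use $f_v(p'+\nu) = f_v(p') + O(|p'|^{-3})$. The integral
would diverge logarithmically unless $f_v$ vanishes on the plane $\nu^\perp$. As
$\nu$ varies, these planes cover an open set. Since $f_v$ is rational, $f_v = 0$ in
both cases.

Whenever $v \neq 0$ and $f_v = 0$, the distribution $P_v(\partial)\gamma_v$ is
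supported at the origin, and its Fourier transform is a polynomial. The Fourier
transform of $|p|^{-2}$ in $\R^3$ is a multiple of $|y|^{-1}$. Therefore
$$
P_v(y)\left( 3|v^Ty|^2 - |v|^2|y|^2 \right)|y|^{-5}
$$
is equal to a polynomial for $y \neq 0$. Since $|y|$ is not a rational function,
this expression vanishes identically. The second factor is non-zero for $y \neq 0$
orthogonal to ${\rm Re}\,v$ and ${\rm Im}\,v$, so $P_v = 0$. We have shown that
$v^TX_\beta\bar v = 0$ for $|\beta| = n$. This holds for all complex $v$ if $n$ is
odd, and for all real $v$ if $n$ is even, in which case $X_\beta$ is real and
symmetric. Thus $X_\beta = 0$ for all $|\beta| = n$. This contradiction proves the
claim.

We can now select finitely many $q_{p_i,v_i}$ whose convex hull in
${\cal P}/{\cal P}_0$ contains zero in its interior. This property is stable under
small changes of $p_i$, so we may take the vectors $\pm p_i$ rational and distinct.
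It is also preserved when all $p_i$ are multiplied by a common denominator $k$,
because $q_{kp,v}(\xi) = q_{p,v}(\xi/k)$. Finally, such a family spans
${\cal P}/{\cal P}_0$, and zero is a combination of its elements with strictly
positive coefficients.
\end{proof}

\begin{proposition}
\label{proposition-tensor} There are an integer $n_0$, independent of $h$, and a
smooth periodic real symmetric matrix $B(x)$ with
\begin{equation}
\label{bound-B} |B - bI| \leq Ch, \qquad |\nabla B| \leq C,
\end{equation}
which have the following property. For every smooth Bloch vector field $u$, there
is a smooth Bloch vector field $\psi$ such that
\begin{equation}
\label{bound-psi} \|\psi\|_0 + h\|\psi\|_1 \leq C\|u\|_{n_0}, \qquad
\|(\curl\curl - B)\psi - (\cC^*\cC - b)u\|_0 \leq Ch^{37}\|u\|_{n_0}.
\end{equation}
\end{proposition}

\begin{proof}
With the data of Lemma \ref{lemma-span}, consider the real symmetric matrix
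$$
\cV(x,y) = z^2S(x) + z\sum_ia_i(x)
\left( v_iv_i^Te^{ip_i\cdot y} + \bar v_i\bar v_i^Te^{-ip_i\cdot y} \right),
\qquad S = \sum_{n=0}^{N-1}z^nS_n, \quad a_i = \sum_{n=0}^{N-1}z^na_{i,n}.
$$
The real symmetric matrices $S_n(x)$ and the real functions $a_{i,n}(x)$ are to be
found. On trigonometric polynomials $\sum_pe^{ip\cdot y}u_p(x)$, let $\cL$ act by
$\cL_p$ on the $p$-th amplitude and let $\Pi_0$ select $u_0$. Let $G$ act by $G_p$
for $p \neq 0$ and by zero for $p = 0$. Then $\cL G = I - \Pi_0$. On fields
independent of $y$, define
$$
{\cal T} = \sum_{k\geq0}(G\cV)^k, \qquad \Sigma = \Pi_0\cV{\cal T}.
$$
Since $\cV$ is divisible by $z$, each power of $z$ occurs in only finitely many
terms and with finitely many harmonics. The relation ${\cal T} = I + G\cV{\cal T}$
gives the Lyapunov--Schmidt identity
\begin{equation}
\label{LS} (\cL - \cV){\cal T} = \cL - \Sigma .
\end{equation}
By Lemma \ref{lemma-inverse}, every term $\Pi_0\cV(G\cV)^k\Pi_0$ is a real
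symmetric element of ${\cal R}$, and so is $\Sigma$.

We have $\Pi_0\cV\Pi_0 = z^2S$. The term $\Pi_0\cV G\cV\Pi_0$ carries the factor
$z^2$, and it pairs only opposite harmonics with the same index $i$. All further
terms carry the factor $z^3$. Let $s_n(x) \in {\cal P}$ be the coefficient of
$z^{n+2}$ in the symbol of $\Sigma$, truncated to degree less than $N$ in $\xi$. By
(ii), (\ref{symbol-G}) and (\ref{jets}),
$$
s_0 = S_0 - b^{-1}\sum_ia_{i,0}^2q_i, \qquad
s_n = S_n - 2b^{-1}\sum_ia_{i,0}a_{i,n}q_i + F_n, \quad 1 \leq n < N .
$$
Here $F_n$ takes values in ${\cal P}$. It is a polynomial in $b^{\pm1}$, in the
unknowns $S_k$, $a_{i,k}$ with $k < n$, and in their derivatives.

The operator ${\cal B}$ is of the first order. Hence the symbol of $-z^4{\cal B}$
is divisible by $z^3$, and its coefficients are regular ${\cal P}$-valued
functions. We match them one after another. First take $a_{i,0} = a_i^0$ and
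$S_0 = b^{-1}\sum_i(a_i^0)^2q_i$, so that $s_0 = 0$. By Lemma \ref{lemma-span}, the
linear map
$$
(S,(a_i)) \mapsto S - 2\sum_ia_i^0a_iq_i
$$
is onto ${\cal P}$. A fixed right inverse of this map determines regular functions
$S_n$ and $b^{-1}a_{i,n}$ for which $s_n$ has the required value, for
$n = 1,\dots,N-1$. After these steps, the symbol of $\Sigma + z^4{\cal B}$ contains
only monomials of total degree at least $N$ in $(\xi,z)$. By (i), this formal
series of operators is divisible by $z^N$.

Let ${\cal T}'$ be the sum of the terms of ${\cal T}$ up to the power $z^{N+1}$.
The operator $\cL - \cV$ is a Laurent polynomial in $z$ with the lowest power
$z^{-2}$. It follows from (\ref{LS}) that
$$
(\cL - \cV){\cal T}' - (\cL + z^4{\cal B})
$$
is a finite sum of terms $z^ke^{ip\cdot y}T$, where $k \geq N$ and $T$ is a
differential operator with regular coefficients. The number of these terms and
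their orders are bounded independently of $h$. We now set $z = h$ and $y = x/h$,
and define $B = bI + \cV$ and $\psi = {\cal T}'u$. The harmonics $e^{ip\cdot x/h}$
are periodic because $L/h$ is an integer. In view of (\ref{target}), the bounds
(\ref{bound-B}) and (\ref{bound-psi}) follow.
\end{proof}

\section{Lyapunov--Schmidt reductions for isotropic media}

It remains to replace the matrix $B$ by a scalar function. We do this with
oscillations on the much shorter scale $h^{38}$ (Lemma \ref{lemma-scalar}). A
hypothetical Bloch wave of the resulting medium is then split in Fourier space. Its
part outside a fixed ball is small by ellipticity. Its part inside the ball, which
contains all resonant wave vectors, is small by Proposition
\ref{proposition-model}.

\begin{lemma}
\label{lemma-scalar} Let $B$ be given by Proposition \ref{proposition-tensor}. For
small $h$, there is a smooth positive periodic scalar function $\tilde b$ with
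\begin{equation}
\label{bound-b} |\tilde b - b| \leq Ch^{1/2}, \qquad
|\nabla(\tilde b - b)| \leq Ch^{1/2-38},
\end{equation}
which has the following property. For every smooth Bloch vector field $\psi$, there
are a smooth scalar Bloch field $f$ and a smooth Bloch vector field $Y$ such that
\begin{equation}
\label{corrector} \|Y\|_0 + \|\tilde b(\psi + \nabla f) - B\psi - \curl Y\|_0
\leq Ch^{37}\left( \|\psi\|_0 + h\|\psi\|_1 \right).
\end{equation}
\end{lemma}

\begin{proof}
Write $B = b(I + hZ(x))$. By (\ref{bound-B}), the symmetric matrix $Z(x)$ stays in
a fixed closed ball and $|\nabla Z| \leq Ch^{-1}$. Let $e_1,e_2,e_3$ be the
standard basis and let $\nu_1,\dots,\nu_6$ be the vectors $e_j \pm e_k$ with
$j < k$. The projections $P_i = \frac12\nu_i\nu_i^T$ form a basis of the real
symmetric matrices, and $\sum_iP_i = 2I$. Fix $\tau$ so large that
$\tau I - Z = \frac12\sum_it_i^2P_i$ has a solution with all $t_i \geq 1$ for every
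$Z$ in the ball. For small $\kappa$, consider
$$
\rho(y) = 1 + \kappa^2\tau + \kappa\sum_{i=1}^6t_i\cos(\nu_i\cdot y),
\qquad y \in \R^3/2\pi\Z^3 .
$$
Let $\chi_j(y)$ be the solution of $\dv_y(\rho(e_j + \nabla_y\chi_j)) = 0$ with
zero mean. The homogenized matrix $H$, whose $j$-th column is the mean of
$\rho(e_j + \nabla_y\chi_j)$, is real and symmetric. These objects depend smoothly
on $(\kappa,t)$, and
$$
\nabla_y\chi_j = -\kappa\sum_it_i\cos(\nu_i\cdot y)P_ie_j + O(\kappa^2), \qquad
H = I + \kappa^2\Big( \tau I - \frac12\sum_it_i^2P_i \Big) + O(\kappa^3).
$$
Thus $\kappa^{-2}(H - I)$ is smooth up to $\kappa = 0$, where its derivative in $t$
is invertible for positive $t_i$. By the Implicit Function Theorem and compactness,
the equation $H = I + \kappa^2Z$ has a smooth solution $t = t(Z,\kappa)$ for all
$Z$ in the ball and all small $\kappa$.

Take $\kappa = h^{1/2}$ and $Z = Z(x)$, so that $bH = B$. A periodic solenoidal
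field with zero mean is a curl, whence
$$
\rho(e_j + \nabla_y\chi_j) = He_j + \curl_y\Theta_j ,
$$
where we choose $\Theta_j$ solenoidal with zero mean. The functions $\chi_j(x,y)$
and $\Theta_j(x,y)$ are bounded, and their gradients in $x$ are $O(h^{-1})$. Put
$\delta = h^{38}$, substitute $y = x/\delta$, and define
$$
\tilde b = b\rho, \qquad f = \delta\sum_j\chi_j\psi_j, \qquad
Y = \delta\,b\sum_j\Theta_j\psi_j .
$$
Periodicity is preserved because $L/\delta$ is an integer, and (\ref{bound-b})
follows from the formula for $\rho$. In the expression
$\tilde b(\psi + \nabla f) - B\psi - \curl Y$, the terms without the factor
$\delta$ cancel. The other terms, as well as $Y$, are bounded by
$C\delta(h^{-1}|\psi| + |\nabla\psi|)$. This proves (\ref{corrector}).
\end{proof}

\begin{proofof}{Theorem \ref{theorem-gap}}
Set $\varepsilon_h(x) = \omega^{-2}\tilde b(Lx)$ and $\omega_h = L\omega$. Then
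(\ref{bound-epsilon}) follows from (\ref{bound-b}). Suppose that
$\lambda\omega_h^2 \in \sigma(M_{\varepsilon_h})$ with $|\lambda - 1| \leq h^{37}$.
After rescaling, we obtain a Bloch field $E$ with
\begin{equation}
\label{wave} \curl\curl E = \lambda\tilde bE, \qquad \|E\|_0 = 1 .
\end{equation}
It satisfies $\|\curl E\|_0 \leq C$ and $\dv(\tilde bE) = 0$. Expand $E$ in the
Fourier series over $k \in \theta + L^{-1}\Z^3$ and let $\Pi$ be the projection
onto the modes with $|k| \leq R$.

We first estimate the non-resonant part. The divergence condition can be written as
$$
\dv E = \dv\left( (1 - \tilde b/b)E \right) + \tilde b\,\nabla(b^{-1})\cdot E .
$$
Decomposing each Fourier coefficient of $E$ into the parts orthogonal and parallel
to $k$, we get
$$
\|(I - \Pi)E\|_0 \leq R^{-1}\|\curl E\|_0 + \|(1 - \tilde b/b)E\|_0 + CR^{-1}
\leq C\left( R^{-1} + h^{1/2} \right).
$$
Fix $R$, independently of $h$, so that the right-hand side is at most $\frac12$ for
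small $h$. Then $\|\Pi E\|_0^2 \geq \frac34$.

We now estimate the resonant part. Let $u$ be the solution of (\ref{model}) with
$F = \Pi E$. Since $R$ is fixed, $\|u\|_{n_0} \leq Ch^{-36}$. Let $\psi$ be given
by Proposition \ref{proposition-tensor}, and let $f$ and $Y$ be given by Lemma
\ref{lemma-scalar}. We test (\ref{wave}) with $\psi + \nabla f$ and divide by
$\lambda$. Using (\ref{corrector}), we obtain
$$
\lambda^{-1}\langle\curl\psi,\curl E\rangle
= \langle\tilde b(\psi + \nabla f),E\rangle
= \langle B\psi,E\rangle + \langle Y,\curl E\rangle + O(h^{37}\|u\|_{n_0}).
$$
The term with $Y$ is also $O(h^{37}\|u\|_{n_0})$. Moreover,
$\langle\curl\psi,\curl E\rangle = \lambda\langle\tilde b\psi,E\rangle
= O(\|u\|_{n_0})$, so the factor $\lambda^{-1}$ can be replaced by $1$ with the
same error. Together with (\ref{bound-psi}), this gives
$$
\|\Pi E\|_0^2 = \langle(\cC^*\cC - b)u,E\rangle
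= \langle(\curl\curl - B)\psi,E\rangle + O(h^{37}\|u\|_{n_0})
= O(h^{37}\|u\|_{n_0}) = O(h).
$$
For small $h$, this contradicts $\|\Pi E\|_0^2 \geq \frac34$.
\end{proofof}

\begin{proofof}{Theorem \ref{theorem-main}}
We return to the period $2\pi$. For $n \in \mathbb{N}$, let ${\cal U}_n$ be the set
of all $\varepsilon \in X^\alpha_+$ such that some $\lambda > n$ does not belong to
$\sigma(M_\varepsilon)$. The condition $\lambda \notin \sigma(M_\varepsilon)$ means
that $\curl\curl - \lambda\varepsilon$ has a bounded inverse in $L^2(\R^3;\C^3)$.
This property survives uniformly small changes of $\varepsilon$, so ${\cal U}_n$ is
open.

Next, the functions satisfying Assumption \ref{assumption} are dense in
$X^\alpha_+$. Indeed, let $\varepsilon$ be smooth and positive, and let $\zeta$ be
the cut-off function from (\ref{mirror}). For small $r$, define
$\phi_r(t) = t - t\,\zeta(t/(2r))$ on $[-\pi,\pi]$ and extend it by
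$\phi_r(t + 2\pi) = \phi_r(t) + 2\pi$. The functions
$$
\varepsilon_0(x) = \varepsilon(\phi_r(x_1),\phi_r(x_2),\phi_r(x_3))
$$
satisfy Assumption \ref{assumption}. They have uniformly bounded gradients and
converge to $\varepsilon$ uniformly as $r \to 0$, hence also in $C^{0,\alpha}$.

Fix such a function $\varepsilon_0$ and apply Theorem \ref{theorem-gap}.
Interpolation between the two bounds (\ref{bound-epsilon}) gives
$$
\|\varepsilon_h - \varepsilon_0\|_{C^{0,\alpha}} \leq Ch^{1/2 - 50\alpha} \to 0
\qquad \mbox{as } h \to 0,
$$
since $\alpha < \frac{1}{100}$. Also $\varepsilon_h \in {\cal U}_n$ for small $h$.
Thus every ${\cal U}_n$ is dense. The set $X^\alpha_+$ is open in a Banach space,
so $\bigcap_n{\cal U}_n$ is a dense $G_\delta$ subset by the Baire theorem. For
$\varepsilon$ in this subset, both $\sigma(M_\varepsilon)$ and its complement are
unbounded above. Hence there are infinitely many gaps, and they reach arbitrarily
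high frequencies.
\end{proofof}

\begin{proofof}{Corollary \ref{corollary-main}}
Take $\alpha = \frac{1}{200}$ and choose $\varepsilon \in \bigcap_n{\cal U}_n$
within the distance $\delta/2$ of the constant $1 + \delta/2$.
\end{proofof}

\begin{remark}
{\rm The exponent $\frac{1}{100}$ results from the scales (\ref{scales}), which
were chosen for simplicity. The gradients of the perturbations are not bounded as
$h \to 0$, so the proof does not decide the conjecture for Lipschitz or smooth
permittivities. The cubic lattice enters through Step 1 of Lemma \ref{lemma-flux},
where each mirror has to be invariant along the normals of the other two.}
\end{remark}

\end{document}
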